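\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Gm}{{\mathbb G}_{\rm m}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\al}{{\boldsymbol\alpha}}
\newcommand{\e}{\varepsilon}
\numberwithin{equation}{section}

\title{Sharp Bounds for Polynomial-Exponential Equations.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
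We determine how fast the number of integer solutions of a polynomial-exponential equation over a number field can grow with the degree of its polynomial coefficients.

Consider an equation with $k$ terms in $s$ unknowns, with polynomials of degree at most $D$ and with bases in a number field of degree $d$. Under the hypothesis of Laurent's finiteness theorem we show that there are at most $C(k,s,d)D^s$ non-degenerate solutions. This order is attained for every choice of the bases. The bound of Schlickewei and Schmidt has the shape $\exp(cD^{3s})$. Over an arbitrary field of characteristic zero we obtain a bound which is still polynomial in $D$.

In particular, a non-degenerate linear recurrence of order $t$ with $k$ distinct roots has at most $C(k)t$ zeros if its terms are rational, and at most $t^{c(k)}$ zeros in general.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field of characteristic zero, let $P_1,\ldots,P_k\in K[X_1,\ldots,X_s]$ have total degree at most $D$, where $D\geq1$, and let $\al_1,\ldots,\al_k\in(K^*)^s$. With the notation $\al^x=\alpha_1^{x_1}\cdots\alpha_s^{x_s}$, we consider the equation
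\begin{equation}\label{eq}
P_1(x)\al_1^x+\cdots+P_k(x)\al_k^x=0,\qquad x\in\Z^s.
\end{equation}
Its solutions are classified by their vanishing subsums. For a partition $\cP$ of $\{1,\ldots,k\}$, let $S(\cP)$ be the set of $x\in\Z^s$ such that
\begin{equation}\label{blocks}
\sum_{i\in b}P_i(x)\al_i^x=0\qquad\hbox{for every block } b\in\cP,
\end{equation}
while no proper non-empty subsum of any of these sums vanishes. Every solution of \eqref{eq} lies in some $S(\cP)$. We write $i\sim j$ when $i$ and $j$ are in the same block, and we put
$$
G(\cP)=\{x\in\Z^s\;\vert\;\al_i^x=\al_j^x\hbox{ whenever }i\sim j\}.
$$
Laurent \cite{La} proved that $S(\cP)$ is finite if $G(\cP)=\{0\}$. In 2000 Schlickewei and Schmidt bounded its cardinality.

\begin{theorem}[\cite{SS}]\label{SchSch}
Suppose that the $\al_i$ and the $P_i$ are defined over a number field of degree $d$, and that $G(\cP)=\{0\}$. Let $B$ be the larger of $s$ and $\sum_i\binom{s+\deg P_i}{s}$. Then $|S(\cP)|\leq 2^{35B^3}d^{6B^2}$.
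\end{theorem}

A good example to keep in mind is
\begin{equation}\label{two}
\alpha_1^{x_1}\cdots\alpha_s^{x_s}=f(x_1,\ldots,x_s),
\end{equation}
where $f$ is a polynomial and $\alpha_1,\ldots,\alpha_s$ are multiplicatively independent.

For fixed $k,s,d$, the bound of Theorem~\ref{SchSch} grows like $\exp(cD^{3s})$. In the other direction, interpolation produces about $D^s$ solutions. This leaves a wide gap.

\medskip
\noindent{\bf Question}: {\it What is the true order of growth, as a function of $D$, of the largest possible number of solutions?}
\medskip

We prove that interpolation is optimal up to a constant factor.

\begin{theorem}\label{sharp}
Suppose that the coordinates of the $\al_i$ lie in a number field of degree $d$, and that $G(\cP)=\{0\}$. Then
$$
|S(\cP)|\leq C\,d^{4s(k+s)}D^s,
$$
where $C$ depends only on $k$ and $s$. Conversely, for any $\al_i$, $\cP$ and $D$ there are $P_i$ of degree at most $D$ with $|S(\cP)|\geq D^s/s!$.
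\end{theorem}

Thus the count has the order which B\'ezout's theorem gives for $s$ algebraic equations of degree $D$. The analogy persists on subvarieties.

\medskip
\noindent{\bf Addendum to Theorem~\ref{sharp}.}\quad An irreducible variety $Y\subseteq\A^s$ over $\Qb$ contains at most $C\,d^{4s(k+s)}(\deg Y)D^{\dim Y}$ points of $S(\cP)$.
\medskip

Neither of the restrictions in the statement can be dropped. The equation $2^{x_1}-2^{x_2}=0$ shows this for the condition on $G(\cP)$, and $(x_1-x_2)(2^{x_1}3^{x_2}-1)=0$ shows it for the condition on subsums.

At the price of a larger exponent, we get a bound polynomial in $D$ which holds in every field.

\begin{theorem}\label{anyfield}
Let $K$ be any field of characteristic zero and suppose that $G(\cP)=\{0\}$. Then $|S(\cP)|\leq(2D)^{c}$, where $c$ depends only on $k$ and $s$.
\end{theorem}

Bounds which do not involve the field were given by Evertse, Schlickewei and Schmidt \cite{ESS} for constant $P_i$, by Schmidt \cite{Sc} for $s=1$, and by Corvaja, Schmidt and Zannier \cite{CSZ} for equation \eqref{two}. The point of Theorem~\ref{anyfield} is its polynomial dependence on $D$.

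For $s=1$ we are counting zeros of a linear recurrence $u_m=\sum_{i=1}^kP_i(m)\alpha_i^m$, with distinct roots $\alpha_i$ and with $P_i\neq0$. Its order is $t=\sum_i(1+\deg P_i)$. It is called non-degenerate if no $\alpha_i/\alpha_j$ with $i\neq j$ is a root of unity.

\begin{corollary}\label{rec}
A non-degenerate linear recurrence of order $t$ with $k$ distinct roots, in characteristic zero, has at most $t^{c(k)}$ zeros. If the roots generate a number field of degree $d$, it has at most $C(k)d^{4k+4}t$ zeros. If its terms are rational, it has at most $C(k)t$ zeros.
\end{corollary}

To see this we may assume $t\geq2$, and we take $D=t$. If $\cP$ has a block with two elements or more, then $G(\cP)=\{0\}$ and the theorems apply. Otherwise $S(\cP)$ consists of roots of $P_1$. For a rational sequence the Galois group permutes the $\alpha_i$, so $d\leq k!$.

Schmidt's bound in \cite{Sc} is triply exponential in $t$. Amoroso and Viada \cite{AV} lowered it to $(8k^a)^{8k^{6a}}$, where $a$ is the largest multiplicity of a root. For fixed $k$ this is doubly exponential in $t$. The $p$-adic method gives a bound linear in $t$ (van der Poorten and Schlickewei \cite{PS}), but that bound also depends on the number of primes dividing the roots.

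\medskip
We turn to the method. Its starting point is that of \cite{SS}. A few solutions control the height of the coefficients, and then the Subspace Theorem takes care of the solutions far away from these. In \cite{SS} the Subspace Theorem is used in a dimension which grows with $B$. Moreover, the determination of the coefficients by Cramer's rule multiplies heights by about $B$. Either of these losses would be too large for us.

We regard the solutions as points $(x,\al^x)$ of a variety $V$, and we take a set of solutions of least diameter which determines the equations of $V$ up to degree $2D$. The multiples of the given equation make up a fixed proportion of all forms of that degree. So Siegel's Lemma, applied with a bounded Dirichlet exponent, yields equations for $V$ at the cost of only a constant factor in the height. This is the device of Thue's method. In its absolute form it is used in the same way by Amoroso, Masser and Zannier \cite[\S3]{AMZ} to construct relations between powers. The new equations still have at most $k$ terms, and the Subspace Theorem is needed only in that dimension. The outcome is the following statement, in which $h$ is the absolute logarithmic Weil height and
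\begin{equation}\label{norm}
\|x\|=\max_{i\sim j}h(\al_i^x/\al_j^x).
\end{equation}

\begin{theorem}\label{main}
Let $K=\Qb$ and $0<\mu\leq1$. Suppose that $\|x\|\geq\mu$ for all non-zero $x\in\Z^s$. Then for every irreducible $Y\subseteq\A^s$ we have
$$
|S(\cP)\cap Y|\leq C\mu^{-2s(k+s)}(\deg Y)D^{\dim Y},
$$
where $C$ depends only on $k$ and $s$.
\end{theorem}

For Theorem~\ref{anyfield} we have to dispose of $\mu$. As in \cite{Sc}, we use the fact that an integer solution also solves all the conjugate equations. Schmidt eliminates the monomials in $x$ linearly, which takes one conjugate for each monomial. We eliminate $x$ itself, which takes only $s+1$ conjugates, and we choose these at random.

All our constants are effectively computable. The method counts the solutions but does not locate them.

\subsection{\tt Plan of the paper}
Section~\ref{app} gives two applications, proves the lower bound in Theorem~\ref{sharp} and says what is left open. Section~\ref{aux} fixes the notation, proves three elementary lemmas and states the known results that we need. In Section~\ref{proofmain} we reduce Theorem~\ref{main} to a Claim about coverings by hypersurfaces, which is proved in Section~\ref{proofclaim}. Theorems~\ref{sharp} and~\ref{anyfield} are deduced in Section~\ref{final}.

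\section{Applications and further remarks}\label{app}

\subsection{\tt Two examples}

{\it Example 1: Polynomials which agree with an exponential}. Let $\alpha_1,\ldots,\alpha_s$ be multiplicatively independent rational numbers. Every solution of \eqref{two} lies in $S(\cP)$ for the partition with one block, and $G(\cP)=\{0\}$. Hence {\it a complex polynomial of degree $D\geq1$ agrees with $\alpha_1^{x_1}\cdots\alpha_s^{x_s}$ at no more than $C(s)D^s$ integer points}. For multiplicatively independent complex $\alpha_i$ the number of such points is at most $(2D)^{c(s)}$.

\medskip
{\it Example 2: Common values of two recurrences}. Let $(u_m)$ and $(v_n)$ be linear recurrences of rational numbers, each of order at most $t$ and with at most $k$ distinct roots. Suppose that none of these roots is a root of unity, and that the groups generated by the two sets of roots share only roots of unity. Then {\it there are at most $C(k)t^2$ pairs $(m,n)$ with $u_m=v_n\neq0$}.

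Indeed, such a pair lies in some $S(\cP)$ for the equation $u_m-v_n=0$. Since $u_m\neq0$, some block contains both a root $\alpha$ of the first sequence and a root $\beta$ of the second. The equation $\alpha^{x_1}=\beta^{x_2}$ forces $x_1=x_2=0$, so $G(\cP)=\{0\}$. Theorem~\ref{sharp} applies with $d\leq(k!)^2$.

\subsection{\tt Sharpness}\label{sharpness}
Let $\Sigma$ be the set of $x\in\Z^s$ with non-negative coordinates of sum at most $D$. It has $\binom{D+s}{s}\geq D^s/s!$ elements, and every function $\Sigma\to K$ is the restriction of a polynomial of degree at most $D$. For each block $b$ let $(\lambda_i)_{i\in b}=(1,\ldots,1,1-|b|)$. This vector has sum zero and no vanishing proper subsum. If we choose $P_i$ with $P_i(x)=\lambda_i\al_i^{-x}$ on $\Sigma$, then $\Sigma\subseteq S(\cP)$. This proves the second assertion of Theorem~\ref{sharp}.

\subsection{\tt What remains open}
We do not know whether Theorem~\ref{sharp} holds without the factor involving $d$, that is, whether the exponent in Theorem~\ref{anyfield} can be brought down to $s$. Our constants also grow very fast with $k$, so Corollary~\ref{rec} does not give a bound polynomial in the order alone. Some dependence on the roots is unavoidable in a linear bound: Bavencoffe and B\'ezivin \cite{BB} found non-degenerate recurrences of order $t$ with $\gg t^2$ zeros.

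\section{Notation and Auxiliary Results.}\label{aux}

From now on the constants $c_1,c_2,\ldots$, and those implied by $\ll$, depend only on $k$ and $s$. For $x\in\R^s$ we write $|x|=\max|x_i|$. For $\xi\in\Qb^m$ we denote by $h(\xi)$ the height of $(1:\xi_1:\cdots:\xi_m)$. We denote by $h_2$ the projective height with the euclidean norm at the infinite places, both for non-zero vectors and for subspaces. Recall that $h_2\geq0$, that a subspace and its orthogonal have the same height, and that this height is at most the sum of the heights of the vectors in a basis (see \cite[\S2.8]{BG}).

\subsection{Normalizations}\label{normal}
Let $K=\Qb$ and $G(\cP)=\{0\}$. Discarding the blocks with one element does not change $G(\cP)$ or $\|\cdot\|$, and can only enlarge $S(\cP)$. So we assume that all blocks have at least two elements. In each block we distinguish one index $i$, and we divide \eqref{blocks} by $\al_i^x$. Thus we may assume $\al_i=(1,\ldots,1)$ for the distinguished indices.

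Let $n\leq k-1$ be the number of the other indices, and let $\G=\Gm^n$ be the torus with a coordinate $y_i$ for each of them. For distinguished $i$ we put $y_i=1$. The homomorphism
$$
\varphi\colon\Z^s\rightarrow\G(\Qb),\qquad\varphi(x)=(\al_i^x)_i,
$$
has kernel $G(\cP)$. Hence $\varphi(x)$ is not torsion for $x\neq0$. Also $h(\al_i^x)\leq\|x\|$ for all $i$. The points $(x,\varphi(x))$ with $x\in S(\cP)$ lie in the algebraic set
\begin{equation}\label{V0}
V_0=\Big\{(x,y)\in\A^s\times\G\;\Big\vert\;\sum_{i\in b}P_i(x)y_i=0\hbox{ for all }b\in\cP\Big\}.
\end{equation}

The following choice of coordinates is standard; compare \cite{SS}.

\begin{lemma}\label{reduced}
Under the hypothesis of Theorem~\ref{main}, the function \eqref{norm} extends to a norm on $\R^s$. After a change of basis of $\Z^s$ we have $|x|\leq c_1\|x\|/\mu$ for all $x$, with $c_1\geq1$.
\end{lemma}
\begin{proof}
With normalized absolute values we have $h(\gamma)=\frac12\sum_v\big|\log|\gamma|_v\big|$. Hence $\|\cdot\|$ extends to a seminorm. If it vanished on a line, Dirichlet's approximation theorem would give non-zero integer points of arbitrarily small seminorm. So it is a norm.

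By John's theorem it is within a factor $\sqrt s$ of a euclidean norm $\|\cdot\|_0$. By Hermite's inequality $\Z^s$ has a basis $a_1,\ldots,a_s$ such that $\prod\|a_i\|_0$ is at most a constant times the covolume. For $x=\sum x_ia_i$, Cramer's rule and Hadamard's inequality then give $|x_i|\ll\|x\|_0/\|a_i\|_0\ll\|x\|/\mu$.
\end{proof}

\subsection{Polynomials}
A {\it binomial product} of degree at most $T$ is a polynomial $\binom{X_1}{a_1}\cdots\binom{X_s}{a_s}$ with $a_1+\cdots+a_s\leq T$. These products form a basis of the polynomials of degree at most $T$, and they take integer values on $\Z^s$.

\begin{lemma}\label{binomial}
If $e$ is a binomial product of degree at most $T$ and $x\in\Z^s$, then $|e(x)|\leq\exp\big(2s\sqrt{T|x|}\big)$.
\end{lemma}
\begin{proof}
Put $m=|x|$. Each of the $s$ factors has absolute value at most
$$
\binom{m+T}{T}=\sum_j\binom mj\binom Tj\leq\sum_j\frac{(mT)^j}{j!^2}\leq\exp\big(2\sqrt{mT}\big).\qedhere
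$$
\end{proof}

The next estimate does not depend on the degree of the variety, and this is essential for us.

\begin{lemma}\label{doubling}
Let $A$ be the coordinate ring of a subvariety of $\A^s$, and let $A_m\subseteq A$ be the image of the polynomials of degree at most $m$. Then $\dim A_{2D}\leq2^s\dim A_D$.
\end{lemma}
\begin{proof}
Fix a monomial order which refines the total degree. Call a monomial standard if it is not the leading monomial of an element of the ideal of the variety. The standard monomials of degree at most $m$ form a basis of $A_m$, and divisors of standard monomials are standard. So replacing each exponent $a$ by $\lfloor a/2\rfloor$ maps the basis of $A_{2D}$ to that of $A_D$. The fibres of this map have at most $2^s$ elements.
\end{proof}

\subsection{Known results}
The first one is the Absolute Siegel Lemma which comes from Zhang's theorem on successive minima \cite[Theorem 5.2]{Zh}. See David and Philippon \cite[Lemme 4.7]{DP}, and also \cite[\S3]{GR}.

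\begin{theorem}\label{siegel}
A subspace $U\subseteq\Qb^N$ of dimension $m\geq1$ has a basis $v_1,\ldots,v_m$ with $\sum h_2(v_i)\leq h_2(U)+m\log m+1$.
\end{theorem}

The second is a consequence of the quantitative Subspace Theorem.

\begin{theorem}[\cite{ESS}, Theorem 2.1]\label{ess}
Let $m\geq2$ and let $\Gamma\subset(\Qb^*)^m$ be a subgroup of finite rank $r$. Consider the vectors $(\xi_1z_1,\ldots,\xi_mz_m)$ with $\xi\in\Gamma$, $z\in(\Qb^*)^m$ and
$$
\xi_1z_1+\cdots+\xi_mz_m=1,\qquad h(z)\leq m^{-1}\exp\big(-(4m)^{3m}\big)(1+h(\xi)).
$$
They lie in a union of at most $\exp\big((5m)^{3m}(r+1)\big)$ proper linear subspaces of $\Qb^m$.
\end{theorem}

The third is R\'emond's quantitative Mordell-Lang theorem for tori, which we use only for Theorem~\ref{anyfield}. The value of the exponent, which is explicit in \cite{Re}, plays no role here.

\begin{theorem}[\cite{Re}]\label{remond}
Let $X\subseteq\Gm^N$ be an irreducible variety over $\Qb$ of degree at most $\delta$, where $\delta\geq2$. Let $\Gamma\subset\Gm^N(\Qb)$ be a subgroup of rank at most $r$. Then $X\cap\Gamma$ is covered by at most $\delta^{c(N,r)}$ translates of subtori, each of them contained in $X$.
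\end{theorem}

Finally we recall two facts. By Dobrowolski's theorem \cite{Do} there is an absolute constant $c_0\in(0,1]$ such that
\begin{equation}\label{dob}
h(\gamma)\geq c_0d^{-2}
\end{equation}
for every $\gamma\in\Qb^*$ of degree at most $d$ which is not a root of unity. And by B\'ezout's inequality \cite[Example 8.3.1]{Fu}, the sum of the degrees of the irreducible components of an intersection of subvarieties of a projective space is at most the product of their degrees.

\section{Proof of Theorem~\ref{main}.}\label{proofmain}

We adopt the normalizations of \S\ref{normal} and the coordinates of Lemma~\ref{reduced}. It is enough to bound the cardinality of an arbitrary finite subset $Z$ of $S(\cP)\cap Y$. We put
$$
T=2D.
$$

\noindent{\bf The simplest case.}\quad
We first outline the argument for $P_1(x)+P_2(x)\alpha^x=0$, with $s=1$ and $h(\alpha)\geq1$. This outline is not used later. Take $3D+1$ solutions which span as short an interval as possible, say $[0,L]$. A form $Q_1+Q_2y$ of degree at most $T$ in $x$ vanishes on the curve $y=-P_1/P_2$ as soon as it vanishes at these solutions. The forms which do so make up a space of dimension at least $D+1$ inside a space of dimension $4D+2$, and this space is defined by equations of height $\ll Lh(\alpha)$. By Siegel's Lemma it contains a non-zero form of height $\ll Lh(\alpha)$. Evaluating this form at any other solution $x$, we find that either $Q_2(x)=0$ or $|x|\ll L$. By the minimality of $L$ there are $\ll D$ solutions.

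In general the solutions far from the chosen ones cannot be excluded. They can only be confined to smaller varieties, and we need an induction on the dimension.

\medskip
\noindent{\bf The inductive set-up.}\quad
Let $\cL$ be the space of functions on $\A^s\times\G$ spanned by the $x^a$ and the $x^ay_i$, where $x^a$ runs over the monomials of degree at most $T$. It defines the Segre-Veronese embedding of $\A^s\times\G\subset\PP^s\times\PP^n$ of bidegree $(T,1)$. We write $\deg_\cL$ for the degree in this embedding. With $w=\dim Y$ we have
\begin{equation}\label{degree}
\deg_\cL(Y\times\G)=\binom{w+n}{n}T^w\deg Y.
\end{equation}
For an irreducible closed $V\subseteq V_0$ we put
$$
Z(V)=\{x\in Z\;\vert\;(x,\varphi(x))\in V\}.
$$
If $F$ is a function on $V$ and $x\in Z(V)$, we write $F(x)$ for $F(x,\varphi(x))$.

\begin{definition}
A subset of $Z(V)$ is thin (in $V$) if some polynomial of degree at most $k$ in the elements of $\cL$ vanishes on it, without vanishing identically on $V$.
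\end{definition}

\begin{claim}\label{claim}
Let $V\subseteq V_0$ be irreducible and of positive dimension. Then $Z(V)$ is a union of at most $c_2\mu^{-2s}$ thin sets, with $c_2\geq1$.
\end{claim}

Note that this number depends neither on $D$ nor on the degree of $V$.

\medskip
\noindent{\bf Deduction of Theorem~\ref{main} from Claim~\ref{claim}.}\quad
Put $\kappa=kc_2\mu^{-2s}$. We show by induction on $\dim V$ that
\begin{equation}\label{induction}
|Z(V)|\leq\kappa^{\dim V}\deg_\cL V
\end{equation}
for all irreducible $V\subseteq V_0$. This is clear if $V$ is a point. Otherwise, each thin set lies on the intersection of $V$ with a hypersurface of degree at most $k$ which does not contain $V$. The components of this intersection have dimension $\dim V-1$, and their degrees add up to at most $k\deg_\cL V$. So a thin set has at most $k\kappa^{\dim V-1}\deg_\cL V$ elements, and the Claim gives \eqref{induction}.

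The equations in \eqref{V0} belong to $\cL$. Hence the degrees of the components of $V_0\cap(Y\times\G)$ add up to at most \eqref{degree}. Their dimensions are at most $s+n\leq s+k$. Summing \eqref{induction} over them we get
$$
|Z|\ll\mu^{-2s(k+s)}(\deg Y)D^w,
$$
which is Theorem~\ref{main}.

\section{Proof of Claim~\ref{claim}}\label{proofclaim}

We may assume that $Z(V)$ is not itself thin. Among its subsets which are not thin we choose one, say $Z_0$, whose diameter $\ell$ for the norm $\|\cdot\|$ is least. Since $\dim V>0$, sets with at most one element are thin. Therefore $\ell>0$, and the closure $W$ of the projection of $V$ to $\A^s$ is irreducible of positive dimension. We shall use the following property several times:
\begin{equation}\label{determines}
\hbox{\it an element of $\cL$ which vanishes on $Z_0$ vanishes on $V$.}
\end{equation}

Let $x_0\in Z_0$. The translation by $(x_0,\varphi(x_0))$ preserves $\cL$, and it replaces $P_i(x)$ by $\al_i^{x_0}P_i(x+x_0)$. So we may assume that $0\in Z_0$. Put
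$$
R=c_1\ell/\mu.
$$
Then $\|x\|\leq R$ and $|x|\leq R$ for $x\in Z_0$.

\begin{fact}\label{TR}
We have $T\leq R$.
\end{fact}
\begin{proof}
Some coordinate $X_j$ is non-constant on $W$. If it took at most $T$ values on $Z_0$, the product of the corresponding linear polynomials would contradict \eqref{determines}. So it takes at least $T+1$ integer values, and there are $x,x'\in Z_0$ with $T\leq|x-x'|\leq c_1\|x-x'\|/\mu\leq R$.
\end{proof}

Let $c_3\geq1$ be a large constant, to be fixed at the end. We call $x\in Z(V)$ {\it near} if $\|x\|\leq c_3\mu^{-2}\ell$, and {\it far} otherwise.

\medskip
\noindent{\bf The near solutions.}\quad
By the usual comparison of volumes, the ball of radius $c_3\mu^{-2}\ell$ in $\R^s$ is covered by at most $(1+6c_3\mu^{-2})^s$ balls of radius $\ell/3$. Each of these meets $Z(V)$ in a set of diameter less than $\ell$, which is thin by the choice of $Z_0$.

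It remains to cover the far solutions by $\ll1$ thin sets.

\medskip
\noindent{\bf Equations of small height.}\quad
Let $A$ be the coordinate ring of $W$. It is a domain, and a subring of the coordinate ring of $V$. With the notation of Lemma~\ref{doubling}, let $H=\dim A_T$. We choose a basis $e_1,\ldots,e_H$ of $A_T$ among the binomial products of degree at most $T$. Since $H\leq(T+1)^s$, Fact~\ref{TR} gives
\begin{equation}\label{logH}
1+\log(kH)\ll R.
\end{equation}

Fix a block $b$. By means of our basis we identify $(A_T)^b$ with $\Qb^{|b|H}$. Consider the space of relations
$$
\cR=\Big\{Q=(Q_i)_{i\in b}\in(A_T)^b\;\Big\vert\;\sum_{i\in b}Q_iy_i=0\hbox{ on }V\Big\}.
$$

\begin{lemma}\label{small}
There are a thin set $Z_b$ and a subset $\cR_b\subset\cR$ with at most $k2^k$ elements, with the following properties.
\begin{itemize}
\item[i)] For $Q\in\cR_b$, $i\in b$ and $x\in Z(V)$ we have $h(Q_i(x))\ll R+\sqrt{T|x|}$.
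\item[ii)] For each $x\in Z(V)\setminus Z_b$ there is $Q\in\cR_b$ such that no proper non-empty subsum of $\sum_{i\in b}Q_i(x)\al_i^x$ vanishes.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{determines}, $\cR$ is the orthogonal of the space spanned by the vectors
$$
\big(e_a(x)\al_i^x\big)_{1\leq a\leq H,\;i\in b},\qquad x\in Z_0.
$$
By Lemma~\ref{binomial} and \eqref{logH}, each of these has height at most
$$
2s\sqrt{T|x|}+k\|x\|+\tfrac12\log(kH)\ll R.
$$
At most $kH$ of them are linearly independent, so $h_2(\cR)\ll HR$. By Theorem~\ref{siegel} and \eqref{logH}, $\cR$ has a basis whose heights add up to at most $c_4HR$. We call a vector of this basis {\it small} if its height is at most $2^sc_4R$. Fewer than $2^{-s}H$ of the basis vectors fail to be small.

Let $P=(P_i)_{i\in b}\in(A_D)^b$. It is not zero, because $0\in Z_0\subseteq S(\cP)$ gives $P_i(0)\neq0$. The space $\cR$ contains $A_D\cdot P$. As $A$ is a domain, this subspace has dimension $\dim A_D$, which is at least $2^{-s}H$ by Lemma~\ref{doubling}. So it meets the span of the small vectors non-trivially. In particular $P$ is a linear combination of small vectors over the fraction field of $A$.

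Choose small vectors $Q^{(0)},\ldots,Q^{(r-1)}$ which are linearly independent over this field, with $r$ maximal. Then $1\leq r\leq k$, and $P$ lies in their span. Let $\Delta\in A$ be a non-zero $r\times r$ minor of the matrix that they form. It is a polynomial of degree $r$ in elements of $\cL$, so
$$
Z_b=\{x\in Z(V)\;\vert\;\Delta(x)=0\}
$$
is thin. We scale each $Q^{(j)}$ so that one of its $|b|H$ coordinates is $1$, and we put
$$
\cR_b=\big\{Q^{(0)}+\tau Q^{(1)}+\cdots+\tau^{r-1}Q^{(r-1)}\;\big\vert\;\tau=1,2,\ldots,k2^k\big\}.
$$

Since $r\leq k$, the coordinate vector of any $Q\in\cR_b$ has affine height $\ll R$. The $e_a(x)$ are rational integers, so i) follows from Lemma~\ref{binomial} and \eqref{logH}.

Now let $x\in Z(V)\setminus Z_b$. By Cramer's rule, $\Delta P$ is a combination of the $Q^{(j)}$ with coefficients in $A$. Hence $P(x)$ is a linear combination of the vectors $Q^{(j)}(x)\in\Qb^{\,b}$. Let $J$ be a proper non-empty subset of $b$. The linear form $v\mapsto\sum_{i\in J}v_i\al_i^x$ does not vanish at $P(x)$, because $x\in S(\cP)$. So it does not vanish at all the $Q^{(j)}(x)$, and its value at $\sum_j\tau^jQ^{(j)}(x)$ is a non-zero polynomial in $\tau$ of degree less than $k$. There are fewer than $2^k$ sets $J$, so one of our values of $\tau$ is a root of none of these polynomials. This proves ii).
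\end{proof}

\noindent{\bf The far solutions.}\quad
Let $b$ be a block and $Q\in\cR_b$. The functions $w_i=Q_iy_i$ $(i\in b)$ on $V$ are restrictions of elements of $\cL$, and their sum is zero. They may satisfy further linear relations over $\Qb$, and we must not obtain one of these again from the Subspace Theorem. We therefore pass to minimal relations. We call $J\subseteq b$ a {\it circuit} for $Q$ if the functions $w_i$ $(i\in J)$ are linearly dependent over $\Qb$, and $J$ is minimal with this property.

\begin{fact}\label{circuit}
Let $x\in Z(V)$ lie outside all the sets $Z_b$. Then there are a block $b$, an element $Q\in\cR_b$, a circuit $J$ for $Q$ and indices $i,j\in J$ such that
$$
h(\al_i^x/\al_j^x)\geq\|x\|/k,\qquad\hbox{and}\qquad w_l(x)\neq0\ \hbox{ for all }l\in b.
$$
\end{fact}
\begin{proof}
Take a block $b$ in which the maximum in \eqref{norm} is attained, and take $Q$ as in Lemma~\ref{small} ii). Since $|b|\geq2$, no $w_l(x)$ vanishes.

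Join two elements of $b$ by an edge if they lie in a common circuit. Every linear relation among the $w_l$ is a sum of relations supported on circuits. Applying this to $\sum_{l\in b}w_l=0$, we see that the sum of the $w_l$ over a connected component of our graph vanishes on $V$, and hence at $x$. By the choice of $Q$ the graph is connected. So the two indices which realize $\|x\|$ are joined by a path with fewer than $k$ edges. By the triangle inequality for the height, one of these edges has the required property.
\end{proof}

There are $\ll1$ possibilities for $(b,Q,J,i,j)$. We fix one which occurs, and we consider the far solutions $x$ attached to it by Fact~\ref{circuit}. No $w_l$ is the zero function, so $J'=J\setminus\{j\}$ is not empty. The functions $w_l$ $(l\in J')$ are linearly independent, and
\begin{equation}\label{relation}
w_j=\sum_{l\in J'}\lambda_lw_l\quad\hbox{on }V,\qquad\lambda_l\in\Qb^*.
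\end{equation}
By \eqref{determines}, the $w_l$ $(l\in J')$ remain independent as functions on $Z_0$. Hence the $\lambda_l$ are obtained by Cramer's rule from the values of the $w_l$ $(l\in J)$ at $|J'|<k$ points of $Z_0$. By Lemma~\ref{small} i) and Fact~\ref{TR}, these values have height $\ll R$. Thus $h(\lambda_l)\ll R$.

We evaluate \eqref{relation} at our far solution $x$ and divide by $w_j(x)$. This gives
$$
\sum_{l\in J'}\xi_lz_l=1,\qquad\hbox{where}\quad\xi_l=\frac{\al_l^x}{\al_j^x},\quad z_l=\lambda_l\frac{Q_l(x)}{Q_j(x)}\neq0.
$$
The vector $\xi$ lies in a group of rank at most $s$ which does not depend on $x$, and $h(\xi)\geq\|x\|/k>0$. On the other hand $T\leq R=c_1\ell/\mu$, $|x|\leq c_1\|x\|/\mu$ and $\ell\leq\mu^2\|x\|/c_3$. Therefore
$$
h(z)\ll R+\sqrt{T|x|}\ll\mu^{-1}\sqrt{\ell\|x\|}\leq c_3^{-1/2}\|x\|\ll c_3^{-1/2}h(\xi),
$$
where the implied constants do not depend on $c_3$. We now fix $c_3$ so large that
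$$
h(z)\leq\e\,h(\xi),\qquad\e=k^{-1}\exp\big(-(4k)^{3k}\big).
$$
If $|J'|=1$ then $\xi z=1$ and $h(z)=h(\xi)$, which is impossible. So $2\leq|J'|<k$, and Theorem~\ref{ess} applies. It shows that the vectors
$$
(\xi_lz_l)_{l\in J'}=\big(\lambda_lw_l(x)/w_j(x)\big)_{l\in J'}
$$
lie in $\ll1$ proper linear subspaces. Each subspace provides a non-trivial linear combination of the $w_l$ $(l\in J')$ which vanishes at the corresponding solutions. Such a combination comes from $\cL$, and it is not zero on $V$, since these $w_l$ are independent. So these solutions form a thin set.

Together with the sets $Z_b$, we have covered the far solutions by $\ll1$ thin sets. Claim~\ref{claim} is proved, and with it Theorem~\ref{main}.

\section{Proof of Theorems~\ref{sharp} and~\ref{anyfield}}\label{final}

Again it is enough to bound the cardinality of a finite non-empty subset $Z$ of $S(\cP)$.

\medskip
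\noindent{\bf Reduction to algebraic data.}\quad
We use the following specialization theorem (Rumely \cite[Theorem 7]{Ru}; see also \cite[\S2]{CZ}). {\it Let $\mathcal O$ be a finitely generated domain of characteristic zero, let $\rho\in\mathcal O$ be non-zero, and let $\Gamma\subset\mathcal O^*$ be a finitely generated torsion-free group. Then there is a ring homomorphism $\mathcal O\to\Qb$ which is injective on $\Gamma$ and does not vanish at $\rho$.}

Let $\mathcal O$ be generated by the coefficients of the $P_i$, the coordinates of the $\al_i$ and the inverses of these coordinates. Let $\Gamma$ be a torsion-free subgroup of finite index in the group generated by the coordinates of the $\al_i$. Let $\rho$ be the product of all the proper non-empty subsums in \eqref{blocks}, over all $x\in Z$. After specialization we still have $Z\subseteq S(\cP)$ and $G(\cP)=\{0\}$. If the $\al_i$ were algebraic, they are replaced by conjugates, so $d$ is preserved. Hence we may assume that $K=\Qb$, and we adopt the normalizations of \S\ref{normal}.

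\medskip
\noindent{\bf Proof of Theorem~\ref{sharp} and of its Addendum.}\quad
For $x\neq0$ some coordinate of $\varphi(x)$ is not a root of unity. By \eqref{dob} we may take $\mu=c_0d^{-2}$ in Theorem~\ref{main}, and this gives the upper bounds. The lower bound was proved in \S\ref{sharpness}.\qed

\medskip
The rest of this section proves Theorem~\ref{anyfield}. We shall show that a proportion $(2D)^{-c}$ of $Z$ lies in a translate of a lattice on which $\mu\geq(2D)^{-c}$.

\medskip
\noindent{\bf Elimination of $x$.}\quad
Put $M=s+1$ and $N=Mn$, so that $\G^M=\Gm^N$. Degrees now refer to the standard embeddings in $\PP^N$ and $\PP^{s+N}$. Let $\mathcal G$ be the Galois group of a finite Galois extension of $\Q$ which contains all the data. For $\sigma=(\sigma_1,\ldots,\sigma_M)\in\mathcal G^M$ we put
$$
\varphi_\sigma(x)=(\sigma_1\varphi(x),\ldots,\sigma_M\varphi(x))\in\G^M
$$
and
$$
V_\sigma=\{(x,g_1,\ldots,g_M)\in\A^s\times\G^M\;\vert\;(x,g_j)\in\sigma_jV_0\hbox{ for all }j\}.
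$$
Since the points $x\in Z$ are rational, $(x,\varphi_\sigma(x))$ lies in $V_\sigma$. The degrees of the components of $V_\sigma$ add up to at most $(D+1)^{kM}$.

For an algebraic subgroup $U\subseteq\G^M$ and $1\leq j\leq M$ we define the algebraic subgroup
$$
U_j=\{g_j\;\vert\;(g_1,\ldots,g_M)\in U,\ g_1=\cdots=g_{j-1}=1\}\subseteq\G.
$$
We have $\dim U=\sum_j\dim U_j$. The numbers $\dim U_j$ depend only on the identity component $U^\circ$.

\begin{definition}
Let $\delta\geq1$. We say that $U$ is $\delta$-admissible if it is defined by at most $N$ equations $g^a=1$, with $a\in\Z^N$ and $|a|\leq\delta$, and if $U_j$ is finite for some $j$.
\end{definition}

There are at most $(2\delta+1)^{N^2}$ such subgroups. For each of them, a finite $U_j$ satisfies
\begin{equation}\label{order}
|U_j|\leq N!\,\delta^N.
\end{equation}
Indeed, $U\cap\{g_1=\cdots=g_{j-1}=1\}$ is defined by an integer matrix with entries of size at most $\delta$. The number of its components is the greatest common divisor of the minors whose order is the rank, and each component maps to one point of $U_j$.

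\begin{lemma}\label{cosets}
Let $V\subseteq V_\sigma$ be irreducible of degree at most $\delta$, where $\delta\geq2$. Then the set of $x\in Z$ with $(x,\varphi_\sigma(x))\in V$ is a union of at most $\delta^{c_5}$ subsets, each of which is mapped by $\varphi_\sigma$ into a coset of a $\delta^{c_5}$-admissible subgroup.
\end{lemma}
\begin{proof}
We use induction on $\dim V\leq s+N$, allowing the constant to grow at each step. Let $X\subseteq\G^M$ be the closure of the projection of $V$. It has degree at most $\delta$, so it is the set of common zeros of some polynomials of degree at most $\delta$.

The singular points of $X$, if there are any, lie on a hypersurface of degree at most $\delta$ which does not contain $X$. To find one, project the projective closure of $X$ finitely and birationally onto a hypersurface, and pull back a non-zero partial derivative of its equation. So the $x$ for which $\varphi_\sigma(x)$ is singular on $X$ give points of at most $\delta^2$ proper subvarieties of $V$, of degree at most $\delta^2$. The induction hypothesis takes care of them.

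By Theorem~\ref{remond}, applied to $\varphi_\sigma(\Z^s)$, the other points $\varphi_\sigma(x)$ are covered by at most $\delta^{c(N,s)}$ translates of subtori contained in $X$. Consider one of these translates which does contain such a point. We write it as $gU'$, where $g=\varphi_\sigma(x)$ is a smooth point of $X$ and $(x,g)\in V$. It suffices to find a $\delta$-admissible group $U\supseteq U'$.

We construct $U$ as in Bombieri and Zannier \cite{BZ}. Let $U''$ be the group defined by all the characters which are trivial on $U'$ and whose exponent satisfies $|a|\leq\delta$. Take a polynomial of degree at most $\delta$ which vanishes on $X$, and group its monomials according to their restrictions to $U'$. By the independence of characters, each group of terms vanishes at $g$, and hence on $gU''$. Thus $gU''\subseteq X$. Let $U\supseteq U''$ be defined by a maximal independent subset of these characters. Then $U^\circ\subseteq U''$, so $gU^\circ\subseteq X$. We have to prove that some $U_j$ is finite.

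Let $F_j\subseteq\G$ be the fibre of $\sigma_jV_0$ above our point $x$, and let
$$
I=gU^\circ\cap(F_1\times\cdots\times F_M).
$$
We estimate the local dimension $\dim_gI$ in two ways. As $X$ and $gU^\circ$ are smooth at $g$, the latter is defined in the former, near $g$, by $\dim X-\dim U$ equations. So its inverse image in $V$ has dimension at least $\dim V-\dim X+\dim U\geq\dim U$ at $(x,g)$. Fixing the first $s$ coordinates, we obtain
\begin{equation}\label{lower}
\dim_gI\geq\dim U-s.
\end{equation}

Next, $F_j$ contains no translate of a non-trivial subtorus through $g_j=\sigma_j\varphi(x)$. For suppose that it contains a translate of a subtorus through $g_j$. In each block, group the terms according to the restriction of $y_i$ to this subtorus. The sum of each group vanishes at $g_j$. Since $x\in S(\cP)$, each block forms a single group. As $y_i=1$ for the distinguished index, all the $y_i$ are trivial on the subtorus, which is therefore trivial.

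It follows that $g_jU_j\cap F_j$ has dimension at most $\dim U_j-1$ at $g_j$ whenever $U_j$ is infinite. Let $I_j$ be the part of $I$ on which the first $j$ components are $g_1,\ldots,g_j$. The $j$-th projection maps $I_{j-1}$ to $g_jU_j\cap F_j$, with fibre $I_j$ above $g_j$. Hence
$$
\dim_gI_{j-1}\leq\dim_gI_j+\dim_{g_j}(g_jU_j\cap F_j).
$$
Here $I_0=I$ and $I_M=\{g\}$. If all the $U_j$ were infinite, we would get
$$
\dim_gI\leq\sum_{j=1}^M(\dim U_j-1)=\dim U-s-1,
$$
contrary to \eqref{lower}.
\end{proof}

\noindent{\bf Averaging over the conjugates.}\quad
We apply Lemma~\ref{cosets} to the components of $V_\sigma$. This gives a number $\eta=(2D)^{c_6}$, the same for all $\sigma$, such that $Z$ has a partition into at most $\eta$ parts, each mapped by $\varphi_\sigma$ into a coset of an $\eta$-admissible subgroup. By the Cauchy-Schwarz inequality, at least $|Z|^2/\eta$ pairs $(x,x')\in Z^2$ lie in a common part. For these pairs $\varphi_\sigma(x-x')$ belongs to an $\eta$-admissible subgroup.

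For $u\in\Z^s$ let $d(u)$ be the degree over $\Q$ of the point $\varphi(u)$. Choose $\sigma\in\mathcal G^M$ uniformly at random, and let $U$ be an $\eta$-admissible group, with $U_j$ finite. Once $\sigma_1,\ldots,\sigma_{j-1}$ are given, the condition $\varphi_\sigma(u)\in U$ confines $\sigma_j\varphi(u)$ to at most one coset of $U_j$. But $\sigma_j\varphi(u)$ is uniformly distributed among $d(u)$ points. So this condition has probability at most $|U_j|/d(u)$. We sum over all $U$ and over all pairs, and we use \eqref{order}. This gives
$$
\frac{|Z|^2}{\eta}\leq(2\eta+1)^{N^2}N!\,\eta^N\sum_{x,x'\in Z}\frac1{d(x-x')}.
$$
Hence, with $\Lambda=(2D)^{c_7}$, there is $x_0\in Z$ such that $\sum_{x\in Z}1/d(x-x_0)\geq2|Z|/\Lambda$. The terms with $d(x-x_0)>\Lambda$ contribute at most $|Z|/\Lambda$. Therefore the set
$$
Z'=\{u\in Z-x_0\;\vert\;d(u)\leq\Lambda\}
$$
has at least $|Z|/\Lambda$ elements.

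\medskip
\noindent{\bf End of the proof of Theorem~\ref{anyfield}.}\quad
Choose in $Z'$ a basis $u_1,\ldots,u_r$ of its span over $\Q$. Let $E$ be the field generated by the coordinates of $\varphi(u_1),\ldots,\varphi(u_r)$, so that $[E:\Q]\leq\Lambda^s$. For a positive integer $q$ consider the subgroup
$$
L_q=\{u\in\Z^s\;\vert\;\varphi(u)^q\in\G(E)\cdot\G_{\rm tors}\}.
$$
If $u\in Z'$, some positive power of $\varphi(u)$ lies in $\G(E)$. So the conjugates of $\varphi(u)$ over $E$ differ from it by torsion points. Their number $q$ is at most $\Lambda$ and their product lies in $\G(E)$, whence $u\in L_q$. Thus $Z'$ is covered by the groups $L_q$ with $q\leq\Lambda$.

Let $u\neq0$ lie in one of these groups. Some coordinate of $\varphi(u)$ is not a root of unity, and its $q$-th power has the same height as a non-torsion element of $E^*$. By \eqref{dob},
$$
\|u\|\geq c_0q^{-1}[E:\Q]^{-2}\geq c_0\Lambda^{-2s-1}.
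$$
If $L_q\neq\{0\}$, we restrict the equations \eqref{blocks} to $x_0+L_q$ and choose a basis of $L_q$. We get a system of the same kind in at most $s$ unknowns, with polynomials of degree at most $D$. Theorem~\ref{main} applies to it with $\mu=c_0\Lambda^{-2s-1}$. So in all cases
$$
|Z'\cap L_q|\ll\Lambda^{2s(2s+1)(k+s)}D^s.
$$
Summing over $q\leq\Lambda$ we conclude that $|Z|\leq\Lambda|Z'|\leq(2D)^{c_8}$.\qed

\begin{thebibliography}{99}

\bibitem{AMZ} F. Amoroso, D. Masser and U. Zannier, {\it Bounded height in pencils of finitely generated subgroups}, Duke Math. J. {\bf 166} (2017), 2599--2642.

\bibitem{AV} F. Amoroso and E. Viada, {\it On the zeros of linear recurrence sequences}, Acta Arith. {\bf 147} (2011), 387--396.

\bibitem{BB} E. Bavencoffe and J.-P. B\'ezivin, {\it Une famille remarquable de suites r\'ecurrentes lin\'eaires}, Monatsh. Math. {\bf 120} (1995), 189--203.

\bibitem{BG} E. Bombieri and W. Gubler, {\it Heights in Diophantine Geometry}, Cambridge University Press, 2006.

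\bibitem{BZ} E. Bombieri and U. Zannier, {\it Algebraic points on subvarieties of $\Gm^n$}, Internat. Math. Res. Notices (1995), no. 7, 333--347.

\bibitem{CSZ} P. Corvaja, W. M. Schmidt and U. Zannier, {\it The Diophantine equation $\alpha_1^{x_1}\cdots\alpha_n^{x_n}=f(x_1,\ldots,x_n)$. II}, Trans. Amer. Math. Soc. {\bf 362} (2010), 2115--2123.

\bibitem{CZ} P. Corvaja and U. Zannier, {\it Finiteness of integral values for the ratio of two linear recurrences}, Invent. Math. {\bf 149} (2002), 431--451.

\bibitem{DP} S. David and P. Philippon, {\it Minorations des hauteurs normalis\'ees des sous-vari\'et\'es des tores}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) {\bf 28} (1999), 489--543.

\bibitem{Do} E. Dobrowolski, {\it On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. {\bf 34} (1979), 391--401.

\bibitem{ESS} J.-H. Evertse, H. P. Schlickewei and W. M. Schmidt, {\it Linear equations in variables which lie in a multiplicative group}, Ann. of Math. {\bf 155} (2002), 807--836.

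\bibitem{Fu} W. Fulton, {\it Intersection Theory}, second edition, Springer, 1998.

\bibitem{GR} \'E. Gaudron and G. R\'emond, {\it Minima, pentes et alg\`ebre tensorielle}, Israel J. Math. {\bf 195} (2013), 565--591.

\bibitem{La} M. Laurent, {\it \'Equations exponentielles-polyn\^omes et suites r\'ecurrentes lin\'eaires, II}, J. Number Theory {\bf 31} (1989), 24--53.

\bibitem{PS} A. J. van der Poorten and H. P. Schlickewei, {\it Zeros of recurrence sequences}, Bull. Austral. Math. Soc. {\bf 44} (1991), 215--223.

\bibitem{Re} G. R\'emond, {\it Sur les sous-vari\'et\'es des tores}, Compositio Math. {\bf 134} (2002), 337--366.

\bibitem{Ru} R. Rumely, {\it Notes on van der Poorten's proof of the Hadamard quotient theorem, I and II}, S\'eminaire de Th\'eorie des Nombres, Paris 1986--87, Progr. Math. {\bf 75}, Birkh\"auser, 1988, 349--409.

\bibitem{SS} H. P. Schlickewei and W. M. Schmidt, {\it The number of solutions of polynomial-exponential equations}, Compositio Math. {\bf 120} (2000), 193--225.

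\bibitem{Sc} W. M. Schmidt, {\it The zero multiplicity of linear recurrence sequences}, Acta Math. {\bf 182} (1999), 243--282.

\bibitem{Zh} S. Zhang, {\it Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. {\bf 8} (1995), 187--221.

\end{thebibliography}

\end{document}
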